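\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ex}[equation]{Example}
\def\ga{\mathfrak{a}} \def\gg{\mathfrak{g}} \def\gk{\mathfrak{k}}
\def\gl{\mathfrak{l}} \def\gm{\mathfrak{m}} \def\gs{\mathfrak{s}}
\def\C{\mathbb{C}} \def\E{\mathbb{E}} \def\cA{\mathcal{A}}
\def\cL{\mathcal{L}} \def\cP{\mathcal{P}}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pf}{Pf} \DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\title{Limits of Compact Commutative Spaces:\\
Sharp Bounds for Spherical Functions, and Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spherical functions of the classical compact symmetric spaces as
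the rank tends to infinity, with no restriction on the highest weight or on the
point. First we bound every spherical function by a negative power of the degree
of its representation. The exponent is determined by one spherical function $z$,
essentially the normalized trace, and it is asymptotically best possible. Then we
show that the random walk with steps in an arbitrary isotropy orbit $Kx$ has
cutoff at time $\log N/\log(1/|z(x)|)$ whenever that time tends to infinity, $N$
being the matrix size. This covers all conjugacy classes of $SU(N)$, $Spin(N)$
and $Sp(N/2)$. Finally we find the positive definite spherical functions on a
large class of direct limits formed with nonstandard embeddings. For Grassmann
manifolds we assume that the subspaces have comparable dimension and codimension.
\end{abstract}

\section{Introduction}

Let $(G,K)$ be a compact Gelfand pair and $M=G/K$. Harmonic analysis on $M$ rests
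on three facts; see \cite{W2007}.
\begin{enumerate}
\item $L^2(M)$ is a multiplicity free sum of irreducible representations
$\pi_\lambda$.
\item Averaging over the translates of an orbit $Kx$ acts on the coefficients of
$\pi_\lambda$ by a scalar, the value $\varphi_\lambda(x)$ of the spherical function.
\item A $K$--invariant probability measure $\mu$ has an $L^2$ density exactly when
$\sum_\lambda\deg\pi_\lambda\,|\int\varphi_\lambda\,d\mu|^2$ is finite, and that
sum is the squared norm of the density.
\end{enumerate}

Wolf \cite{W2011} carried the first fact over to direct limits of compact
symmetric spaces. He aligned the fundamental highest weights given by the
Cartan--Helgason Theorem and rescaled by the degrees $\deg\pi_\lambda$. To use the
other two facts in the limit one must compare $\varphi_\lambda(x)$ with
$\deg\pi_\lambda$, uniformly in $\lambda$, in $x$ and in the rank. That comparison
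is the subject of this paper.

Let $M$ be a classical symmetric space of $N\times N$ matrices. It has a
distinguished spherical function $z$, which for a group manifold is $\tr(g)/N$.
The corresponding degree is of order $N^2$, so
\begin{equation}\label{alpha}
\alpha(x)=\frac{\log(1/|z(x)|)}{2\log N}
\end{equation}
is asymptotically the exponent that expresses $|z(x)|$ as a negative power of that
degree. Our main result, Theorem \ref{main}, says that the same exponent works for
all the other spherical functions. Given $\varepsilon>0$ there is $\alpha_0>0$
such that, for $N$ large,
$$
|\varphi_\lambda(x)|\leqq(\deg\pi_\lambda)^{-\min\{(1-\varepsilon)\alpha(x),\,\alpha_0\}}
\qquad\text{for all }\lambda\text{ and all }x.
$$
The proof writes $\varphi_\lambda$ as the $K$--average of a product of minors of a
unitary matrix, one minor for each fundamental weight. An integration by parts on
$K$ gives decay of a suitable order for all $\lambda$. A concentration argument
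then supplies the sharp constant where it is needed.

Next we consider the random walk on $M$ whose steps are uniformly distributed on
an orbit $Kx$. Theorem \ref{cutoff} shows that its mixing time is asymptotic to
$1/(2\alpha(x))$ whenever that quantity tends to infinity, and is bounded if that
quantity is bounded. Finally we return to direct limits and determine their
spherical functions for embeddings far from the standard ones.

For a fixed space the decay of $\varphi_\lambda(x)$ is studied in \cite{C1988},
and for characters in \cite{HWY2000}, with constants depending on the space and
the point. Asymptotics in the rank, at a fixed point of a standard direct limit,
go back to Vershik and Kerov; see \cite{OO1998}. Bounds like ours are known for
symmetric groups \cite{LS2008,OTT2025} and for finite classical groups
\cite{LT2024}. The spectral approach to cutoff is due to Diaconis and Shahshahani
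\cite{DS1981}. On compact Lie groups, cutoff was proved for plane rotations by
Rosenthal \cite{R1994} (angle $\pi$) and by Hough and Jiang \cite{HJ2017} (other
angles), and for reflections by Porod \cite{P1996}. M\'eliot \cite{M2014} proved it
for Brownian motion on the classical compact symmetric spaces. We know of no
earlier result for arbitrary conjugacy classes or orbits. The closest predecessor
of Section \ref{sec6} is the work of Enomoto and Izumi \cite{EI2016} on block
diagonal limits of unitary groups, where the same two forms of answer appear.

\section{Classical Symmetric Spaces and Conical Functions}\label{sec2}

Let $G$ be compact and simply connected, $\theta$ an involution of $G$,
$K=G^\theta$, and $\gg=\gk+\gs$ the eigenspace decomposition. We take $M=G/K$ from
the following table, where $p\leqq p'$. In lines 1, 4 and 5, $G$ is a product of
two copies of the listed group. In lines 7 and 9, $G$ is the spin cover.
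{\small
\begin{equation}\label{table}
\begin{tabular}{|r|l|c|c|l|}\hline
 & $M$ & $N$ & $d$ & restricted roots\\ \hline\hline
1& $SU(p)$ & $p$ & 1 & $A_{p-1}$\\
2& $SU(p)/SO(p)$ & $p$ & 1 & $A_{p-1}$\\
3& $SU(2p)/Sp(p)$ & $2p$ & 2 & $A_{p-1}$\\ \hline
4& $Spin(N)$, $p=[N/2]$ & $N$ & 1 & $B_p$ or $D_p$\\
5& $Sp(p)$ & $2p$ & 1 & $C_p$\\ \hline
6& $SU(p+p')/S(U(p)\times U(p'))$ & $p+p'$ & 1 & $BC_p$ or $C_p$\\
7& $SO(p+p')/SO(p)\times SO(p')$ & $p+p'$ & 1 & $B_p$ or $D_p$\\
8& $Sp(p+p')/Sp(p)\times Sp(p')$ & $2p+2p'$ & 2 & $BC_p$ or $C_p$\\
9& $SO(2n)/U(n)$, $p=[n/2]$ & $2n$ & 2 & $BC_p$ or $C_p$\\
10& $Sp(p)/U(p)$ & $2p$ & 1 & $C_p$\\ \hline
\end{tabular}
\end{equation}}
We call lines 1--3 type $A$. Throughout, we fix $B\geqq5$ and assume
\begin{equation}\label{standing}
p\geqq10\quad\text{and}\quad N\leqq Bp.
\end{equation}
The second condition restricts only lines 6--8. The letters $c,C$ denote positive
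constants depending only on $B$.

Let $\rho$ be the vector representation of $G$ on $V=\C^N$, taken on the first
factor in the group cases. Define unitary matrices
$$
q(gK)=\rho(g)\rho(\theta g)^{-1},\quad\text{so that}\quad
q(gx)=\rho(g)q(x)\rho(\theta g)^{-1}.
$$
In lines 6--10, $\rho(\theta g)=J\rho(g)J$ for a selfadjoint involution $J$, whose
eigenspaces have dimensions $N'$ and $N''$. We write $\|\cdot\|$ for the
Hilbert--Schmidt norm, and $\E$ for the Haar average over $k\in K$.

Choose $\ga$ maximal abelian in $\gs$. Its weights on $V$ are
$\chi_1,\dots,\chi_p$, with sum zero, in type $A$. Otherwise they are
$\pm\chi_1,\dots,\pm\chi_p$ and possibly $0$. Each nonzero weight has multiplicity
$d$. Let $F_j$ be the sum of the weight spaces of $\chi_1,\dots,\chi_j$, and $P_j$
the orthogonal projection on it. Outside type $A$, define $P_{-j}$ likewise from
$-\chi_1,\dots,-\chi_j$.

With the usual positive system, the Cartan--Helgason Theorem
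\cite[Ch.~V, Thm.~4.1]{H1984} shows that each $\xi_j=2(\chi_1+\dots+\chi_j)$ is a
spherical highest weight, and that every spherical highest weight is of the form
$$
\lambda=\sum\nolimits_j n_j\xi_j,\qquad n_j\geqq0 .
$$
Here $n_1,\dots,n_{p-1}$ and $2n_p$ are integers. In type $A$ the index $j=p$ is
omitted. In type $D_p$ we may first have to replace $\chi_p$ by $-\chi_p$, which
changes nothing below. Put $\bar\jmath=\min(j,p-j)$ in type $A$ and
$\bar\jmath=j$ otherwise.

Let $e$ be a $K$--fixed unit vector and $v$ a highest weight vector of
$\pi_\lambda$. The {\bf conical function} is
$\Delta_\lambda(gK)=\langle\pi_\lambda(g)e,v\rangle/\langle e,v\rangle$. We
abbreviate $\Delta_{\xi_j}$ to $\Delta_j$. The next lemma is classical; compare
\cite{C1988}.

\begin{lem}\label{conical}
We have $\varphi_\lambda(x)=\E\,\Delta_\lambda(kx)$ and
$\Delta_{\lambda+\mu}=\Delta_\lambda\Delta_\mu$. Moreover
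$\Delta_j^d=\det(P_jq|_{F_j})$. In particular $|\Delta_j|\leqq1$ and
$|\Delta_\lambda|=\prod|\Delta_j|^{n_j}$.
\end{lem}

\begin{proof}
The first formula holds because $\E\,\pi_\lambda(k)$ is the projection on $e$.
Extend all functions holomorphically to $G_\C$. Let $N^\pm$ be the unipotent groups
of the positive and negative restricted roots. On the open set $N^-A_\C K_\C$ we
have $\Delta_\lambda(nak)=a^\lambda$, which gives the second formula. There
$q(nak)=\rho(n)\rho(a)^2\rho(\theta n)^{-1}$ with $\theta n\in N^+$. As $N^+$
preserves $F_j$ and $N^-$ preserves $F_j^\perp$, the minor equals $a^{d\xi_j}$.
\end{proof}

If $d=2$ there is a nondegenerate skew form $\omega$ on $V$ with
$\omega(\rho(g)u,\rho(\theta g)v)=\omega(u,v)$. In line 3 it is the form defining
$K$. In lines 8 and 9 it is $\omega_G(u,Jv)$, where $\omega_G$ is the
$G$--invariant bilinear form. Then the forms $\omega(q(x)\cdot,\cdot)$ are skew,
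and distinct $\ga$--weight spaces are $\omega$--orthogonal. Comparing squares, and
values at the base point, of analytic functions we obtain
\begin{equation}\label{pf}
\Delta_j(x)=\Pf\big(\omega(q(x)\cdot,\cdot)|_{F_j}\big)\big/\Pf(\omega|_{F_j}).
\end{equation}
In type $A$, $\det q=1$, so complementary principal minors of $q$ are complex
conjugate. If $k_0\in K$ reverses the order of the $\chi_i$, it follows that
\begin{equation}\label{dual}
\Delta_j(x)=\overline{\Delta_{p-j}(k_0x)} .
\end{equation}

In all cases $\Delta_1=d^{-1}\tr(P_1q)$. Now define
$$
z=\varphi_{\xi_1},\qquad \sigma=1-|z|^2,\qquad q_0(x)=\E\,q(kx),\qquad T=q-q_0 .
$$
Set $N_*=N$ in lines 1--5 and $N_*=4N'N''/N$ in lines 6--10. Then
$cN\leqq N_*\leqq N$.

\begin{lem}\label{moments}
{\rm(a)} $P_jq_0P_j=zP_j$, \ $z=1-(N-\tr q)/N_*$, \ and $\|T\|^2=N_*\sigma$.

{\rm(b)} $\E\,|\tr(AT(kx))|^2\leqq C\|A\|^2\sigma(x)/N$ for all $A\in\End V$.

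{\rm(c)} $\E\,|z(gkx)-z(g)z(x)|^2\leqq C\sigma(g)\sigma(x)/N^2$.
\end{lem}

\begin{proof}
(a) In lines 1--5, $K$ is irreducible on $V$, so $q_0=\tr(q)/N$ and the assertions
are immediate. In lines 6--10, $q_0$ acts by real scalars $z',z''$ on the two
eigenspaces of $J$. Since $\tr(qJ)=\tr J$, we have $N'(1-z')=N''(1-z'')$. Since
$J$ interchanges opposite weight spaces, $P_jJP_j=0$. Hence $P_jq_0P_j=zP_j$ with
$z=(z'+z'')/2$. Now substitute in $\tr q=N'z'+N''z''$ and
$\|T\|^2=N-N'z'^2-N''z''^2$.

(b) The matrix $T(x)$ is orthogonal to the $K$--invariants of $\End V$. The other
irreducible $K$--submodules of $\End V$ are tensor products of two vector
representations, or symmetric or exterior squares, with invariants removed. All
have dimension at least $p^2/4$. By Schur orthogonality the left side is at most
$4\|A\|^2\|T\|^2/p^2$.

(c) We have $\tr q(gkx)=\tr(q(g^{-1}K)^*q(kx))$. This differs from its mean by
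$\tr(T(g^{-1}K)^*T(kx))$. Apply (a) and (b).
\end{proof}

\section{Decay Theorem for Spherical Functions}\label{sec3}

For $\lambda=\sum n_j\xi_j$ and $a\geqq1$ define
$$
l_a=\sum_{\bar\jmath\geqq a}n_j,\qquad |\lambda|=\sum_a l_a,\qquad
S(\lambda)=N\sum_a\log(1+l_a/N).
$$

\begin{thm}\label{decay}
There is $c_0=c_0(B)>0$ such that, for all $\lambda$ and $x$,
$$
|\varphi_\lambda(x)|\leqq e^{-c_0\sigma(x)S(\lambda)}
=\prod\nolimits_a(1+l_a/N)^{-c_0N\sigma(x)} .
$$
\end{thm}

Fix $x$ and write $q=q(kx)$, regarded as a function of $k$. Put
$$
U_j=\|P_jqP_j\|^2,\qquad R_j=\|(1-P_j)qP_j\|^2=dj-U_j=\tfrac12\|[P_j,q]\|^2 .
$$
With $Y=(1-P_j)qP_j$ we have $|\Delta_j|^{2d}=\det(1-Y^*Y)\leqq e^{-R_j}$.

Define $H_j\in\rho(\ga)$ by $H_j=\sqrt{-1}\,(P_j-j/p)$ in type $A$ and
$H_j=\sqrt{-1}\,(P_j-P_{-j})$ otherwise. These matrices commute and have operator
norm at most $1$. Set
$$
\Gamma_j=\|[H_j,q]\|^2 .
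$$
Outside type $A$ we have $\|[P_{-j},q]\|=\|[P_j,q]\|$. In lines 4 and 5 this follows
from the real or quaternionic structure of $V$, and in lines 6--10 from
$JqJ=q^{-1}$. So $\Gamma_j\leqq8R_j$ in all cases, and Lemma \ref{conical} gives
\begin{equation}\label{gibbs}
|\varphi_\lambda(x)|\leqq\E\exp\Big(-\tfrac1{32}\sum\nolimits_j n_j\Gamma_j\Big).
\end{equation}

Give skew hermitian matrices the inner product $\langle X,Y\rangle=\Re\tr XY^*$.
Let $\nabla$ and $\cL$ be the resulting gradient and Laplacian on $\rho(K)$. We
will use the fact that $\sum_X\|[X,Z]\|^2\leqq2N\|Z\|^2$ for every matrix $Z$,
when $X$ runs over an orthonormal set of skew hermitian matrices.

\begin{lem}\label{laplace}
$\cL\Gamma_j\geqq c\,\bar\jmath N\sigma(x)-CN\Gamma_j$ at every point of $K$.
\end{lem}

\begin{proof}
Write $H=H_j$ and let $Y$ run over an orthonormal basis of $\rho(\gk)$. The
operator $\sum_Y(\ad Y)^2$ acts on the irreducible $K$--module $\rho(\gs)$ by a
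scalar $-\kappa$, with $0\leqq\kappa\leqq2N$. Differentiating
$\Gamma_j(e^{tY}k)=\|[e^{-tY}He^{tY},q]\|^2$ twice gives
$$
\cL\Gamma_j=2Q-2\kappa\Gamma_j,\qquad Q=\sum\nolimits_Y\|[[Y,H],q]\|^2 .
$$
Let $\gl$ be the centralizer of $H$ in $\rho(\gg)$ and $\gm$ its orthocomplement
there. Put $\gm_\gk=\gm\cap\rho(\gk)$ and $\gm_\gs=\gm\cap\rho(\gs)$. Then $\gm$ is
their orthogonal sum, except in the group cases, where both equal $\gm$. The map
$\ad H$ interchanges $\gm_\gk$ and $\gm_\gs$, and its singular values there are $1$
or $2$.

For a subspace $\mathfrak v$ let $I(\mathfrak v)=\sum\|[X,q]\|^2$, summed over an
orthonormal basis of $\mathfrak v$. Then $I(\gm_\gs)\leqq Q$. The identity
$[[H,X],q]=[H,[X,q]]-[X,[H,q]]$ gives $I(\gm_\gk)\leqq8I(\gm_\gs)+4N\Gamma_j$.
Thus
\begin{equation}\label{Im}
I(\gm)\leqq9Q+4N\Gamma_j .
\end{equation}

Now $I(\gm)=\langle(\Omega_\gg-\Omega_\gl)q,q\rangle$, where $\Omega_\gg$ and
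$\Omega_\gl$ are the nonnegative Casimir operators of $\rho(\gg)$ and $\gl$ on
$\End V$. We claim that $\Omega_\gg-\Omega_\gl\geqq\bar\jmath/6$ on the
orthocomplement of the scalars.

Take an irreducible $\rho(\gg)$--submodule with highest weight $\nu\ne0$, and in it
an irreducible $\gl$--submodule with highest weight $\mu$. With $\beta$ running
over the roots of $\rho(\gg)$, the eigenvalue in question is
$$
|\nu|^2+\sum_{\beta>0}|\langle\nu,\beta\rangle|
-|\mu|^2-\sum_{\beta>0,\ \beta(H)=0}|\langle\mu,\beta\rangle| .
$$
The function $|\cdot|^2+\sum_{\beta>0}|\langle\cdot,\beta\rangle|$ is convex and
Weyl group invariant, so it is at least as large at $\nu$ as at $\mu$. The
eigenvalue is therefore at least
$\sum_{\beta>0,\,\beta(H)\ne0}|\langle\mu',\beta\rangle|$, where $\mu'=\mu$ if
$\mu\neq0$ and $\mu'=\nu$ if $\mu=0$.

Each nonzero term of this sum is at least $\frac12$. There is at least one, because
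$\rho(\gg)$ is simple and so the roots with $\beta(H)\ne0$ span. In the standard
coordinates $e_i$ of $\rho(\gg)$, the weight $\mu'$ has at most two nonzero
entries; let one be in position $a$. For at least $\bar\jmath$ indices $i$, a root
$e_a\pm e_i$ is nonzero on $H$, with at most one loss for $i=a$. Discarding the
indices in the support of $\mu'$ leaves at least $\bar\jmath-2$ nonzero terms.
Since $\frac12\max(1,\bar\jmath-2)\geqq\bar\jmath/6$, the claim follows.

The distance from $q$ to the scalars is at least $\|T\|$. Hence
$I(\gm)\geqq\bar\jmath N_*\sigma(x)/6$, and (\ref{Im}) completes the proof.
\end{proof}

The point of the next estimate is that $\Gamma_i$ does not appear on the right.

\begin{lem}\label{gradient}
$|\langle\nabla\Gamma_j,\nabla\Gamma_i\rangle|\leqq64\,\Gamma_j$ for all $i$ and $j$.
\end{lem}

\begin{proof}
Put $\cA Z=2Z-qZq^{-1}-q^{-1}Zq$, so $\Gamma_j=\langle\cA H_j,H_j\rangle$. We have
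$q=\rho(s)$ with $\theta s=s^{-1}$, so $\cA$ preserves $\rho(\gs)$. Therefore
$[H_j,\cA H_j]\in\rho(\gk)$ and $\nabla\Gamma_j=-2[H_j,\cA H_j]$. As $H_i$ and
$H_j$ commute,
$$
\langle\nabla\Gamma_j,\nabla\Gamma_i\rangle
=-4\big\langle\cA H_j,\,[H_i,[H_j,\cA H_i]]\big\rangle .
$$
Here $\|\cA H_j\|\leqq2\Gamma_j^{1/2}$ and $\ad H_i$ has norm at most $2$. The
Leibniz rule gives $\|[H_j,q^{\pm1}H_iq^{\mp1}]\|\leqq2\Gamma_j^{1/2}$, so
$\|[H_j,\cA H_i]\|\leqq4\Gamma_j^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Let $F=\sum m_i\Gamma_i$ with $m_i\geqq0$, and put $h=\sum m_i$. Integration by
parts and Lemma \ref{gradient} give
$$
\E\big[(\cL\Gamma_j)e^{-F}\big]
=\E\big[\langle\nabla\Gamma_j,\nabla F\rangle e^{-F}\big]
\leqq64h\,\E\big[\Gamma_je^{-F}\big].
$$
Together with Lemma \ref{laplace} this says
$$
-\frac{\partial}{\partial m_j}\log\E\,e^{-F}
=\frac{\E[\Gamma_je^{-F}]}{\E\,e^{-F}}\geqq\frac{c\,\bar\jmath N\sigma(x)}{N+h}.
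$$
Raise the $m_j$ from $0$ to $n_j/32$ one at a time, in order of decreasing
$\bar\jmath$. The index being raised has $\bar\jmath\geqq a$ precisely while
$h<l_a/32$. At the end, therefore,
$$
-\log\E\,e^{-F}\geqq cN\sigma(x)\sum\nolimits_a\log\Big(1+\frac{l_a}{32N}\Big)
\geqq\frac c{32}\,\sigma(x)S(\lambda).
$$
Now apply (\ref{gibbs}).
\end{proof}

\section{Comparison with the Degree}\label{sec4}

\begin{thm}\label{main}
For every $\varepsilon>0$ there are $\alpha_0>0$ and $N_0$, depending only on
$\varepsilon$ and $B$, with the following property. If $M$ is a space of
{\rm(\ref{table})} satisfying {\rm(\ref{standing})} and $N\geqq N_0$, then
$$
|\varphi_\lambda(x)|\leqq(\deg\pi_\lambda)^{-\min\{(1-\varepsilon)\alpha(x),\,\alpha_0\}}
$$
for every spherical highest weight $\lambda$ and every $x\in M$, where $\alpha(x)$
is given by {\rm(\ref{alpha})}.
\end{thm}

We attach Young diagrams to $\lambda$. Outside type $A$, let $\nu^+$ have
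$\lceil n_j\rceil$ columns of length $j$ for each $j$, and let $\nu^-$ be empty. In
type $A$, let $\nu^+$ have $n_j$ columns of length $j$ for each $j\leqq p/2$, and
let $\nu^-$ have $n_j$ columns of length $p-j$ for each $j>p/2$. The rows satisfy
$\nu^\pm_a\leqq2l_a$. Hence
\begin{equation}\label{boxes}
\text{the first $N$ columns of $\nu^+$ and $\nu^-$ contain at most $CS(\lambda)$ boxes.}
\end{equation}

Fix $0<\eta<1/(2B)$. If the $b$-th column of $\nu^\pm$ has length $j_b$, put
$m_b=\max(j_b,b)$. Call the column {\bf short} if $m_b\leqq\eta N$. Let $\sum'$
denote summation over the short columns of both diagrams, and put
$$
W(\lambda)=\sum\nolimits'j_b\log(N/m_b).
$$

\begin{lem}\label{degree}
$\log\deg\pi_\lambda\leqq2W(\lambda)+C_\eta S(\lambda)$, where $C_\eta$ depends
only on $\eta$ and $B$.
\end{lem}

\begin{proof}
Let $s_\nu$ be the dimension of the $GL(V)$--module with diagram $\nu$. We first
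show that $\deg\pi_\lambda\leqq s_{\nu^+}^2s_{\nu^-}^2$. Rounding $n_p$ up does not
decrease the degree. The degree is submultiplicative in the highest weight, and in
type $A$ duality interchanges $\xi_j$ and $\xi_{p-j}$. So it suffices to consider
one diagram $\nu=\nu^+$. The translates of $\Delta_\lambda$ span a space of
dimension $\deg\pi_\lambda$.

If $d=1$, then $\Delta_\lambda$ is a product of nested principal minors of $q$.
Under $GL(V)\times GL(V)$ that polynomial generates a module of dimension
$s_\nu^2$. If $d=2$, then by (\ref{pf}) it is a product of nested principal
Pfaffians of a skew form. Under $GL(V)$ that polynomial generates a module of
dimension $s_{\nu\cup\nu}$, where each row of $\nu$ is repeated. The
Littlewood--Richardson rule gives $s_{\nu\cup\nu}\leqq s_\nu^2$. In both cases $G$
acts through the larger group, and the inequality follows.

Let $\mu$ consist of the first $N$ columns of $\nu$. By submultiplicativity,
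$$
s_\nu\leqq s_\mu\prod_{\nu_a>N}\binom{N+\nu_a}{N}.
$$
The logarithm of the product is at most
$\sum_{\nu_a>N}N\log(e(1+\nu_a/N))\leqq CS(\lambda)$.

Next, $s_\mu=\prod(N+b-a)/h(a,b)$, where $(a,b)$ runs over the boxes of $\mu$ and
$h$ is the hook length. In a row with $\mu_a\geqq a$, the hooks of the boxes with
$b\geqq a$ have product at least
$$
(\mu_a-a+1)!=\binom{\mu_a}{a-1}^{-1}\prod_{b=a}^{\mu_a}b
\geqq2^{-\mu_a}\prod_{b=a}^{\mu_a}b .
$$
Treat the boxes with $a>b$ by columns in the same way. We get
$\prod h(a,b)\geqq4^{-|\mu|}\prod\max(a,b)$. Also
$\prod_{a\leqq j_b}\max(a,b)\geqq(m_b/e)^{j_b}$. Therefore
$$
\log s_\mu\leqq\sum\nolimits_{b\leqq N}j_b\log(8eN/m_b).
$$
A column that is not short has $N/m_b<1/\eta$. The lemma now follows from
(\ref{boxes}).
\end{proof}

The action of $K$ on $\End V$ is that of a product of one or two groups $SO$, $SU$,
$U$, $Sp$, each of size at least $p$. In line 6 we use $U(p)\times U(p')$. For the
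Hilbert--Schmidt metric each of these groups satisfies the logarithmic Sobolev
inequality with constant $O(1/p)$; see \cite[\S4.4]{AGZ2010} and
\cite[Appendix]{MM2013}. The inequality passes to products. Thus
$$
\E[f^2\log f^2]-\E[f^2]\log\E[f^2]\leqq(C_1/N)\,\E|\nabla f|^2 ,\qquad C_1=C_1(B).
$$
We use it through the following known form of Herbst's argument; compare
\cite{BG1999}.

\begin{lem}\label{herbst}
Let $F\geqq0$ be smooth with $|\nabla F|^2\leqq AF$, and suppose
$\gamma=C_1A/(4N)\leqq\frac12$. Then $\log\E\,e^{\pm(F-\E F)}\leqq2\gamma\,\E F$.
\end{lem}

\begin{proof}
Put $\psi(s)=\log\E\,e^{\pm sF}$. The inequality for $f=e^{\pm sF/2}$ gives
$s\psi'-\psi\leqq\pm\gamma s^2\psi'$. So $(1\mp\gamma s)\psi(s)/s$ is nonincreasing
on $(0,1]$. Its limit at $0$ is $\pm\E F$. Hence
$\psi(1)\leqq\pm\E F/(1\mp\gamma)$.
\end{proof}

\begin{lem}\label{short}
Let $0<\varepsilon<1$ and $\alpha'=\min(\alpha(x),\frac18)$. If $\eta$ is small
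enough in terms of $\varepsilon$ and $B$, then
$$
\log|\varphi_\lambda(x)|\leqq-2(1-\varepsilon)\alpha'\,W(\lambda)
+C\sqrt\eta\,\sigma(x)S(\lambda).
$$
\end{lem}

\begin{proof}
Put $Z=N^{-4\alpha'}=\max(|z(x)|^2,N^{-1/2})$. For each short column set
$$
u_b=Z^{(1-\varepsilon)y_b},\qquad y_b=\log(N/m_b)/\log N\in(0,1].
$$
Then $u_b\geqq(m_b/N)^{1/2}$ and
$u_b-Z\geqq u_b(1-Z^\varepsilon)\geqq\varepsilon u_b(1-Z)$.

Write $U^b$, $R^b$, $\Delta^b$ for the functions $U_j$, $R_j$, $\Delta_j$ of $kx$
that belong to this column. For a column of $\nu^-$ we form $U^b$ with $1-P_j$ in
place of $P_j$, as (\ref{dual}) allows. Lemma \ref{moments}(a),(b) gives
$$
|z|^2\leqq\frac{\E\,U^b}{dj_b}\leqq|z|^2+\frac{Cj_b}N(1-|z|^2)
\leqq Z+\frac{Cj_b}N(1-Z)\leqq u_b .
$$
The last two steps hold for small $\eta$, because
$Cj_b/N\leqq C\sqrt\eta\,u_b\leqq\varepsilon u_b$.

The inequality of the arithmetic and geometric means gives
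$|\Delta^b|^2\leqq(U^b/dj_b)^{j_b}$. Bounding the logarithm by its tangent at
$u_b$, we obtain
$$
\log|\Delta^b|\leqq\frac{j_b}2\log u_b+\frac{U^b-\E\,U^b}{2du_b}.
$$
The remaining factors of $|\Delta_\lambda|$ are at most $1$. Hence
\begin{equation}\label{tangent}
\log|\Delta_\lambda(kx)|\leqq-2(1-\varepsilon)\alpha'W(\lambda)+X-\E X,\qquad
X=\sum\nolimits'\frac{U^b}{2du_b}.
\end{equation}

Put $X'=\sum'R^b/(2du_b)$, so that $X+X'$ is constant. Since
$\|[Y,q]\|\leqq2\|Y\|$, we have $|\nabla U^b|^2=|\nabla R^b|^2\leqq16\min(U^b,R^b)$.
Also
$$
\sum\nolimits'1/u_b\leqq2\sum\nolimits_{b\leqq\eta N}(N/b)^{1/2}\leqq4\sqrt\eta\,N .
$$
By the Cauchy--Schwarz inequality, both $X$ and $X'$ satisfy the gradient
hypothesis of Lemma \ref{herbst} with $A=32\sqrt\eta\,N$. For small $\eta$ we
conclude
$$
\log\E\,e^{X-\E X}\leqq C\sqrt\eta\,\min(\E X,\E X').
$$
Now $\E X\leqq\frac12\sum'j_b$ and $|z|^2\,\E X'\leqq\frac12\sigma\sum'j_b$. So the
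minimum is at most $\sigma\sum'j_b$, which is at most $C\sigma S(\lambda)$ by
(\ref{boxes}). Exponentiate (\ref{tangent}) and average over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\varepsilon<1$. Add $1-\varepsilon$ times the inequality of Lemma
\ref{short} to $\varepsilon$ times the logarithm of that of Theorem \ref{decay}.
Choose $\eta$ so small that $C\sqrt\eta\leqq\varepsilon c_0/2$. The result is
$$
-\log|\varphi_\lambda(x)|\geqq(1-\varepsilon)^2\alpha'\cdot2W(\lambda)
+\tfrac12\varepsilon c_0\,\sigma(x)S(\lambda).
$$
By Lemma \ref{degree}, the right side is at least
$\min\{(1-\varepsilon)^2\alpha',\,c_1\sigma(x)\}\log\deg\pi_\lambda$, where
$c_1=\varepsilon c_0/(2C_\eta)$. Finally,
$$
\sigma=1-N^{-4\alpha}\geqq\tfrac12\min(1,4\alpha\log N).
$$
Thus $c_1\sigma\geqq\min(c_1/2,\alpha)$ once $\log N\geqq1/(2c_1)$. Replacing
$\varepsilon$ by $\varepsilon/2$ gives the theorem.
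\end{proof}

The factor $1-\varepsilon$ cannot be replaced by a constant greater than $1$.
Indeed $\int_M|z|^2=1/\deg\pi_{\xi_1}$, and this is at most $C/N^2$ by the proof of
Theorem \ref{cutoff} below. So the choice $\lambda=\xi_1$ would violate such a
bound at points where $\alpha(x)$ is small and positive.

For a group manifold, $\varphi_\lambda=\chi/\chi(1)$ and
$\deg\pi_\lambda=\chi(1)^2$, where $\chi$ is an irreducible character. Thus we have

\begin{cor}
For every $\varepsilon>0$ there is $\alpha_0>0$ such that, for large $N$, every
irreducible character $\chi$ of $SU(N)$, $Spin(N)$ or $Sp(N/2)$ satisfies
$$
\frac{|\chi(g)|}{\chi(1)}\leqq
\chi(1)^{-\min\{(1-\varepsilon)\log(N/|\tr g|)/\log N,\ \alpha_0\}}
\qquad\text{for all }g .
$$
\end{cor}

\section{Limit Theorem for Random Walks}\label{sec5}

Fix $x=gK$ with $|z(x)|<1$. Let $\mu_t$ be the law of $k_1gk_2g\cdots k_tgK$, where
the $k_i$ are independent and Haar distributed on $K$. On a group manifold this is
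the random walk whose steps are uniform on a conjugacy class. Let $m$ be the
invariant probability measure on $M$, and put
$$
t_*(x)=\frac{\log N}{\log(1/|z(x)|)}=\frac1{2\alpha(x)} .
$$

\begin{thm}\label{cutoff}
Fix $\varepsilon>0$ and $B$. There is a constant $t_0$ such that the following hold
as $N\to\infty$, uniformly in $M$, $x$ and $t$.

{\rm(a)} If $t\leqq(1-\varepsilon)t_*(x)$, then the total variation distance from
$\mu_t$ to $m$ tends to $1$.

{\rm(b)} If $t\geqq\max\{(1+\varepsilon)t_*(x),t_0\}$, then $\mu_t$ has a density and
$\|d\mu_t/dm-1\|_{L^2(M)}\to0$.

In particular, every sequence of these walks with $t_*\to\infty$ has cutoff at time
$t_*$, both in total variation and in $L^2$.
\end{thm}

We need one fact about degrees. The inequality used in its proof is from
\cite{GLM2012}.

\begin{lem}\label{zeta}
Fix $s>0$. For a simply connected compact simple group of rank $r$, the sum
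$\sum(\deg\pi)^{-s}$ over the nontrivial irreducible representations tends to $0$
as $r\to\infty$.
\end{lem}

\begin{proof}
Let $a_1,\dots,a_r$ be the coefficients of the fundamental weights in the highest
weight of $\pi$. A positive coroot with coefficients $c_i$ contributes the factor
$\sum c_i(1+a_i)/\sum c_i$ to Weyl's degree formula. This is a weighted arithmetic
mean, so
$$
\deg\pi\geqq\prod\nolimits_i(1+a_i)^{v_i},
$$
where $v_i$ is the sum of $c_i/\sum_jc_j$ over the positive coroots.

The node $i$ lies on a path of $n\geqq r-1$ nodes in the Dynkin diagram, say in
position $i'$ from the nearer end. Each subpath gives a positive coroot. For
$\ell\leqq n/2$ there are $\min(\ell,i')$ subpaths with $\ell$ nodes that contain
$i$. So $v_i\geqq c(i'+\log r)$. Each value of $i'$ occurs at most four times.
Hence our sum is at most $\prod_i\zeta(sv_i)-1$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutoff}]
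We have $\int\varphi_\lambda\,d\mu_t=\varphi_\lambda(x)^t$. Choose $\varepsilon'$
with $(1-\varepsilon')(1+\varepsilon)=1+\varepsilon/2$. Apply Theorem \ref{main}
with $\varepsilon'$ and put $t_0=(1+\varepsilon/2)/(2\alpha_0)$. For $t$ as in (b),
$$
\|d\mu_t/dm-1\|^2_{L^2(M)}
=\sum_{\lambda\ne0}\deg\pi_\lambda\,|\varphi_\lambda(x)|^{2t}
\leqq\sum_{\lambda\ne0}(\deg\pi_\lambda)^{-\varepsilon/2}.
$$
This tends to $0$ by Lemma \ref{zeta}.

For (a), let $V_t$ be the variance of $z$ under $\mu_t$. Conditioning on the first
$t$ steps and using Lemma \ref{moments}(c), we get
$$
V_{t+1}\leqq|z(x)|^2V_t+C(1-|z(x)|^2)/N^2 .
$$
Since $V_0=0$, we have $V_t\leqq C/N^2$ for all $t$. The same recursion applied to
the stationary measure $m$ gives $\int|z|^2dm\leqq C/N^2$. For $t$ as in (a), the
mean of $z$ under $\mu_t$ has modulus $|z(x)|^t\geqq N^{\varepsilon-1}$. By
Chebyshev's inequality, the set $\{|z|\geqq\frac12N^{\varepsilon-1}\}$ has
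$\mu_t$--measure tending to $1$ and $m$--measure tending to $0$.
\end{proof}

Part (b) passes to every quotient of $M$. Part (a) passes to every quotient on which
$z$ is defined, such as $SO(N)$ and the unoriented real Grassmann manifolds.

\begin{ex}{\rm
Take one of the standard direct systems of \cite{W2011}, satisfying
(\ref{standing}). Fix a point $x$ of the limit with $q(x)\ne1$. Then $\tr(1-q(x))$
does not depend on the index. So the walks defined by $x$ have cutoff at time
$2N_*\log N/\|q(x)-1\|^2$. For a plane rotation through an angle $\vartheta$ in
$SO(N)$ this is $N\log N/(2-2\cos\vartheta)$, the time found in \cite{R1994} and
\cite{HJ2017}.}\hfill$\diamondsuit$
\end{ex}

\section{Direct Limits with Nonstandard Embeddings}\label{sec6}

When $\lambda$ is small compared with the rank, the same minors give an asymptotic
formula. For fixed $\lambda$ and the unitary group, an estimate of this kind is in
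\cite{EI2016}.

\begin{lem}\label{monomial}
Let $|\lambda|<p/2$. Put $a=\sum_{\bar\jmath=j}jn_j$ and $b=|\lambda|-a$. Then
$$
|\varphi_\lambda(x)-z(x)^a\,\overline{z(x)}^{\,b}|\leqq C|\lambda|(\sigma(x)/N)^{1/2}.
$$
\end{lem}

\begin{proof}
Here $n_p=0$. All the factors $\Delta_j$ and $z$ have modulus at most $1$. By Lemma
\ref{conical} and (\ref{dual}) it therefore suffices to prove
$\E|\Delta_j(kx)-z^j|\leqq Cy$, where $y=j(\sigma/N)^{1/2}$.

Put $Y=P_jT(kx)P_j$. Then $\Delta_j(kx)=\Phi(z+Y)$, where $\Phi$ is the determinant
or the normalized Pfaffian, homogeneous of degree $j$. Write
$$
\Phi(1+sY)=\sum\nolimits_ie_is^i
=\exp\Big(d^{-1}\sum\nolimits_{n\geqq1}(-1)^{n-1}s^n\tr(Y^n)/n\Big),
$$
so that $\Phi(z+Y)=\sum e_iz^{j-i}$. For $n\geqq2$ we have $|\tr Y^n|\leqq\|Y\|^n$.
If $|\tr Y|+\|Y\|^2\leqq\frac14$, this gives
$|\Delta_j-z^j|\leqq C(|\tr Y|+\|Y\|^2)$. Otherwise that bound is trivial. By Lemma
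\ref{moments}(b) its mean is at most $C(y+y^2)$. Since also
$|\Delta_j-z^j|\leqq2$, the assertion follows.
\end{proof}

Now let $(G,K)=\varinjlim(G_n,K_n)$, where the terms come from (\ref{table}) and
satisfy (\ref{standing}) with a fixed $B$. We require only that the homomorphisms
$G_n\to G_{n+1}$ carry $K_n$ into $K_{n+1}$ and induce immersions
$M_n\to M_{n+1}$. They need not commute with the involutions.

Let $\cP$ be the convex set of $K$--bi--invariant positive definite functions on $G$
that are continuous on each $G_n$ and equal $1$ at the identity. Its extreme points
are the {\bf spherical functions} of $(G,K)$. We use two standard facts
\cite[\S\S22--23]{Ol1990}, \cite[\S\S9--10]{Ol2003}. They also apply to every
cofinal subsystem.
\begin{enumerate}
\item[(i)] For $f\in\cP$ the limit $c_f(g)=\lim_n\int_{K_n}f(g^{-1}kg)\,dk$ exists
and is at least $|f(g)|^2$. The function $f$ is spherical if and only if
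$c_f=|f|^2$.
\item[(ii)] For $f\in\cP$ there is a random sequence $(\lambda_n)$ such that
$f|_{G_n}$ is the mean of $\varphi_{\lambda_n}$. Almost surely $\varphi_{\lambda_n}$
converges, uniformly on each $G_m$, to a spherical function. The mean of that limit
is $f$, and the limit equals $f$ if $f$ is spherical.
\end{enumerate}

Let $z_n$, $\sigma_n$ and $N_n$ belong to $M_n$. Put
$$
\delta_n=\int_{G_1}(1-z_n),\qquad w_n=(1-z_n)/\delta_n .
$$
The product $N_n\delta_n$ is bounded for the standard embeddings. We treat the
opposite case.

\begin{thm}\label{limit}
Suppose $N_n\delta_n\to\infty$. If no subsequence of $\{w_n\}$ converges uniformly
on $G_1$, then $\cP=\{1\}$. Otherwise there is a subsequence along which
$\delta_n\to\delta$ and $w_n\to w$ uniformly on each $G_m$, and then:

{\rm(a)} If $\delta>0$, the spherical functions of $(G,K)$ are exactly the
$\tau^a\bar\tau^b$, where $\tau=1-\delta w$ and $a,b\geqq0$ are integers.

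{\rm(b)} If $\delta=0$, they are exactly the $e^{-aw-b\bar w}$, where $a,b\geqq0$
are real.
\end{thm}

\begin{proof}
{\bf Comparison of the levels.} On $G_1$ we have $w_n=1-f_n$, where $f_n$ is a
convex combination of nonconstant spherical functions. Their degrees are at least
$2$, so $\int|f_n|^2\leqq\frac12$ and $\int_{G_1}\sigma_n\geqq\delta_n/2$.

Let $U$ be a neighborhood of $1$ in $G_1$. Since $\gg_m/\gk_m$ is irreducible, it is
spanned by the image of $\Ad(K_m)\gg_1$. So $(K_mUK_m)^{\dim M_m}$ is a neighborhood
of $1$ in $G_m$, and a finite power of it equals $G_m$. The functions
$(1-\Re z_n)^{1/2}$ and $\sigma_n^{1/2}$ are subadditive and $K_n$--bi--invariant.
Also $|1-z_n|\leqq2\int_{G_m}(1-z_n)$ on $G_m$. It follows that
\begin{equation}\label{levels}
\sup\nolimits_{G_m}|1-z_n|\leqq C_m\delta_n\qquad\text{and}\qquad
\sup\nolimits_U\sigma_n\geqq c_U\delta_n .
\end{equation}
In the same way, equicontinuity of the $w_n$ on $G_1$ implies equicontinuity on each
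$G_m$. This provides the subsequence in the statement.

{\bf Reduction to monomials.} Suppose that $\varphi_{\lambda_n}$ converges uniformly
on $G_1$. Then $|\varphi_{\lambda_n}|\geqq\frac12$ on some $U$ for large $n$. By
Theorem \ref{decay} and (\ref{levels}), $\delta_nS(\lambda_n)$ is bounded. Thus
$S(\lambda_n)=o(N_n)$, so all $l_a\leqq N_n$, and $\delta_n|\lambda_n|$ is bounded.
Lemma \ref{monomial} now gives, for each $L$,
\begin{equation}\label{approx}
\varphi_{\lambda_n}-z_n^{a_n}\bar z_n^{\,b_n}=O\big((N_n\delta_n)^{-1/2}\big)
\quad\text{on }\{\sigma_n\leqq L\delta_n\},
\end{equation}
where $a_n+b_n=|\lambda_n|$. Apply this to (ii) along the chosen subsequence. It
shows that every spherical function has the form given in (a) or (b).

Suppose next that $\cP\ne\{1\}$. By (ii) there is a spherical $\varphi\ne1$, and it
is the limit of a sequence $\varphi_{\lambda_n}$. By (\ref{levels}) and
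(\ref{approx}), $\delta_n|\lambda_n|$ is bounded below. Since
$|z_n|^{|\lambda_n|}\to|\varphi|$ uniformly on $G_1$, for each $\varepsilon>0$ there
is a $U$ on which $1-|z_n|\leqq\varepsilon\delta_n$ for large $n$.

Let $f_n'$ be the part of $f_n$ of degree greater than $D$, and put $h_n=f_n'(1)$.
Then $|z_n|\leqq1-\delta_nh_n+\delta_n|f'_n|$, and the $L^2$ norm of $f_n'$ is at
most $h_nD^{-1/2}$. Averaging over $U$ gives $h_n\leqq2\varepsilon$ when
$D\geqq4/\mathrm{vol}(U)$. Only finitely many representations of $G_1$ have degree at
most $D$. So $\{w_n\}$ has a subsequence that converges uniformly on $G_1$. This
proves the first assertion.

{\bf Extremality.} Let $f\in\cP$, $g\in G_m$, and take $(\lambda_n)$ as in (ii). For
$k\in K_n$ we have $\sigma_n(g^{-1}kg)\leqq4\sigma_n(g)\leqq8C_m\delta_n$. By
(\ref{approx}) and Lemma \ref{moments}(c), almost surely
$$
\int_{K_n}\big|\varphi_{\lambda_n}(g^{-1}kg)-|\varphi_{\lambda_n}(g)|^2\big|\,dk\to0 .
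$$
Taking means, we find that $\int_{K_n}|f(g^{-1}kg)-c_f(g)|\,dk\to0$.

In case (a) this gives $c_f=c_\tau^{a+b}$ for $f=\tau^a\bar\tau^b$.

In case (b), all the listed functions are limits of positive definite functions, so
they belong to $\cP$. Positive definiteness of $z_n$ gives
$|w(g^{-1}kg)|\leqq4\Re w(g)$. Applying the above to $e^{-sw}$ with $s$ small shows
that $w(g^{-1}kg)$ tends in $L^1(K_n)$ to a constant $v(g)$. That constant is real
because $w(h^{-1})=\overline{w(h)}$. So $c_f=e^{-(a+b)v}$ for $f=e^{-aw-b\bar w}$.

In both cases the condition $c_f=|f|^2$ is the same for all $(a,b)\ne(0,0)$. Since
$\int_{G_1}w=1$, we have $\cP\ne\{1\}$. By (ii) the condition holds for one such
pair, and therefore for all.
\end{proof}

\begin{ex}{\rm
All three cases occur for the spaces $SU(N)/SO(N)$. The embeddings
$g\mapsto\diag(g,g)$ give case (a). The embeddings $g\mapsto\diag(g,g,1_N)$ give
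case (b). For $g\mapsto g\otimes g$ we have $z_{n+1}=z_n^2$ on $G_n$. Then $w_n\to1$
almost everywhere on $G_1$ while $w_n(1)=0$, so $\cP=\{1\}$.}\hfill$\diamondsuit$
\end{ex}

\section{Summary}

The results hold for the ten families of (\ref{table}), subject to (\ref{standing}).

\medskip\noindent\underline{Spherical functions.}
Every $|\varphi_\lambda(x)|$ is at most
$(\deg\pi_\lambda)^{-\min\{(1-\varepsilon)\alpha(x),\alpha_0\}}$ for large $N$, and
the exponent $\alpha(x)$ is best possible.

\medskip\noindent\underline{Random walks.}
The walk with steps in $Kx$ has cutoff at $\log N/\log(1/|z(x)|)$ whenever this tends
to infinity. Here $z=\tr(q)/N$ in lines 1--5, 9 and 10. For a point of a Grassmann
manifold with principal angles $\vartheta_i$,
$$
z=1-\Big(\frac1p+\frac1{p'}\Big)\sum\sin^2\vartheta_i .
$$

\medskip\noindent\underline{Direct limits.}
If $N_n\delta_n\to\infty$, the spherical functions of the limit are the monomials
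$\tau^a\bar\tau^b$, or the exponentials $e^{-aw-b\bar w}$, or the constant alone.

\medskip\noindent\underline{Cases not covered.}
We have not treated Grassmann manifolds with $p'/p$ unbounded, nor nonsymmetric
Gelfand pairs such as $SU(2n+1)/Sp(n)$. We have not determined the width or the
profile of the cutoff. Theorem \ref{limit} says nothing about nonstandard systems
for which $N_n\delta_n$ stays bounded.

\end{document}
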